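\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{hypothesis}{Main Assumption}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\dG}{d\Gamma}
\newcommand{\Rt}{\mathrm{Re}_\tau\,}
\newcommand{\one}{\mathbf 1}
\newcommand{\spec}{\mathrm{spec}\,}

\begin{document}

\title[Compton scattering in non-relativistic QED]
{Compton Scattering in Non-Relativistic QED:\\
Infrared Factorization and Convergence of Perturbation Theory}
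\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a non-perturbative proof of the Yennie--Frautschi--Suura
description of Compton scattering in the standard model of
non-relativistic QED at small coupling. The amplitudes for the emission
of any number of photons factorize exactly into the Bloch--Nordsieck
coherent factor and remainders that are free of infrared divergences. The
inclusive cross section has a limit when the infrared cutoff is removed,
and obeys the predicted power law in the energy resolution. Its
perturbation series in the fine structure constant is infrared finite to
all orders and converges, on a disc independent of the infrared cutoff
and of the resolution.
\end{abstract}

\maketitle

\section{Introduction}

Radiative corrections to the scattering of an electron diverge
logarithmically when an infrared cutoff $\sigma$ is sent to zero. Since
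the work of Bloch and Nordsieck \cite{BN}, the way to obtain numbers from
QED has been to add up all final states that differ by photons of total
energy below a resolution $\epsilon$. Jauch and Rohrlich \cite{JR} and
Yennie, Frautschi and Suura \cite{YFS} turned this into an algorithm; see
also \cite{We,GY}. It rests on three assertions.
\begin{itemize}
\item[i)] \emph{Factorization.} The infrared singularities of all
amplitudes, real and virtual, are those of the radiation of a classical
current.
\item[ii)] \emph{Cancellation.} The sum over unobserved photons has a
limit as $\sigma\to0$.
\item[iii)] \emph{Exponentiation.} This limit behaves like
$\epsilon^{\cA}$, with an explicit exponent $\cA$ proportional to the
fine structure constant $\alpha$.
\end{itemize}
These assertions are derived by rearranging Feynman diagrams, and they
concern formal power series. The review \cite{DD} singles out the lack of
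a justification of the algorithm from first principles as a basic gap in
the understanding of the infrared problem.

Work outside perturbation theory has mostly followed the proposal of
\cite{Ch,Ki,KF} to attach soft photon clouds to the asymptotic states.
Building on \cite{Fr,Pi1,Pi2}, Chen, Fr\"ohlich and Pizzo
\cite{CFP1,CFP2} constructed such states for Compton scattering in
non-relativistic QED; a simpler construction for Nelson's model is given
in \cite{BDG}. These papers provide vectors in Hilbert space. They do not
determine cross sections, and the expansion of the $S$-matrix in $\alpha$
is discussed in \cite{CFP1} only at leading order.

In the present paper we prove i), ii) and iii) for the exact $S$-matrix
of non-relativistic QED, together with a fourth assertion.
\begin{itemize}
\item[iv)] \emph{Convergence.} The infrared finite remainders in i) are
analytic in the charge, and the inclusive cross section in ii) is
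analytic in $\alpha$, on a disc that depends neither on $\sigma$ nor on
$\epsilon$.
\end{itemize}
Thus the perturbation series for the inclusive cross section is finite in
every order, and its sum is the true cross section. As far as we know,
i)--iv) have not been established before for the scattering of a
recoiling quantum electron.

The closest earlier results are the following. Dybalski \cite{Dy}
proposed a definition of inclusive cross sections in Nelson's model and
verified its consistency in the infrared regular case. Korneev and Frolov
\cite{KoF} proved infrared finiteness and convergence of an expansion for
that model at \emph{finite} times, with bounds that deteriorate for large
times. For \emph{confined} systems, where no cloud appears, scattering
amplitudes have been expanded to any finite order \cite{BFP} and
expressed through resolvents \cite{BDH,Ha}. Analyticity of ground states
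or their energies in massless models is proved in \cite{GH,HH,AH,FFS}.
Pointwise bounds on the photon wave functions of ground states in
Nelson's model are due to Dybalski and Pizzo \cite{DP}.

A classical picture explains the form of our results. A charge whose
velocity changes abruptly from $v$ to $v'$ radiates a coherent state with
a wave function $h(q)\sim|q|^{-3/2}$. Its photons form a Poisson process
with intensity proportional to $d|q|/|q|$. Infinitely many are emitted,
and the probability that their total energy stays below $\epsilon$ is of
order $\epsilon^{\cA}$. A quantum electron recoils each time it emits,
and it exchanges virtual photons with itself. We show that the only
effect of all this on the final photon state is that the Weyl operator
$W(h)$ acts on a Fock vector other than the vacuum. This vector has a
limit as $\sigma\to0$.

As in \cite{CFP1}, the electron is spinless and slower than light, the
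ultraviolet cutoff is fixed, and the coupling is small. We do not
estimate the radius of convergence. Unlike \cite{CFP1}, we use analytic
cutoff functions, and we treat one incoming photon, with any number of
outgoing ones.

\section{Definition of the model}

We set $\hbar=c=m_{el}=1$ and $\alpha=e^2$. Let $\cF$ be the bosonic Fock
space over $L^2(\RR^3\times\{1,2\})$, with vacuum $\Omega$. A photon
label $k$ includes the polarization, and $\int dk$ includes the sum over
polarizations. The polarization vectors $\vec\varepsilon(k)\perp k$ are
real and homogeneous of degree zero. We write $\Gamma$ and $\dG$ for
second quantization, and $H_f=\dG(|k|)$, $P_f=\dG(k)$, $N_f=\dG(1)$.

Since we shall continue in $e$, it is convenient to take both
$a^*(\varphi)=\int\varphi a^*$ and $a(\varphi)=\int\varphi a$ to be
\emph{linear} in $\varphi$. Likewise $x\cdot y$ and $x^2$ are bilinear on
$\CC^3$, and $(X,Y):=\langle\overline X,Y\rangle$ is the bilinear pairing
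on $\cF$.

The form factor, with ultraviolet cutoff $\Lambda$ and infrared cutoff
$\sigma\in[0,1]$, is
\begin{equation}
g(k)=\frac{\chi_\sigma(|k|)}{|k|^{1/2}}\,\vec\varepsilon(k),\qquad
\chi_\sigma(r)=\frac r{r+\sigma}\,\exp\Big(-\frac{r^2}{2\Lambda^2}\Big).
\end{equation}
On $L^2(\RR^3)\otimes\cF$ the Hamiltonian is
\[
H=\tfrac12\big(-i\nabla_x+eA(x)\big)^2+H_f,\qquad
A(x)=a^*(ge^{-ik\cdot x})+a(ge^{ik\cdot x}).
\]
It is the direct integral, over the total momentum $P$, of
\begin{equation}
H(P)=\tfrac12\pi(P)^2+H_f,\qquad \pi(P)=P-P_f+e\big(a^*(g)+a(g)\big).
\end{equation}
For small real $e$ these operators are selfadjoint on
$D(H_f)\cap D(P_f^2)$. In this representation, the creation of a photon
$k$ maps the fiber $P$ to the fiber $P+k$, and
\begin{equation}\label{eq:pull}
H(P+k)\,a^*(k)=a^*(k)\big(H(P)+|k|\big)+e\,g(k)\cdot\pi(P).
\end{equation}

The Bloch--Nordsieck cloud of an electron with velocity $v$, and the
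radiation caused by a change of velocity, are given by
\begin{equation}
f_v(k)=-e\,\frac{v\cdot g(k)}{\omega_v(k)},\qquad
\omega_v(k)=|k|-v\cdot k,\qquad h=f_v-f_{v'} .
\end{equation}
Summed over polarizations, $h(q)^2$ equals
$\alpha\chi_\sigma(|q|)^2|q|^{-3}\,\mathsf b(\hat q)$, where
$\hat q=q/|q|$. Here
\begin{equation}\label{eq:A}
\mathsf b(\hat q)=\Big|\hat q\times\Big(\frac{v'}{1-v'\cdot\hat q}
-\frac{v}{1-v\cdot\hat q}\Big)\Big|^2,\qquad
\cA:=\alpha\int_{S^2}\mathsf b(\hat q)\,d\hat q .
\end{equation}
For real $e$ we therefore have $\|h\|^2=\cA\log(1/\sigma)+O(1)$. For real
$f\in L^2$ we put $W(f)=\exp(a^*(f)-a(f))$.

\subsection{Summary of contents}
Section \ref{sec:results} defines amplitudes and cross sections and
states the results. Section \ref{sec:multi} constructs eigenvectors for a
class of non-selfadjoint Hamiltonians. Section \ref{sec:fact} expresses
the amplitudes through these eigenvectors and proves factorization. The
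sum over soft photons is carried out in Section \ref{sec:sum}. The
reduction formula is proved in the Appendix.

\section{Amplitudes and cross sections}\label{sec:results}

For photons $q_1,\dots,q_n$ we write $Q^0=\sum|q_j|$,
$\vec Q=\sum q_j$ and $Q=(Q^0,\vec Q)$. We put $[n]=\{1,\dots,n\}$ and
$q_S=(q_j)_{j\in S}$.

\begin{hypothesis}\label{hyp}
The numbers $\Lambda>0$ and $\nu\in(0,1)$ are arbitrary but fixed. The
charge satisfies $|e|\le e_0$, where $e_0>0$ is small and depends only on
$\Lambda$ and $\nu$. The initial and final electron velocities and the
outgoing photons satisfy
\begin{equation}\label{eq:range}
\max(|v|,|v'|)+Q^0\le\nu .
\end{equation}
\end{hypothesis}

\subsection{Spectral properties}
We label one-electron states by their velocity, and all expansions in $e$
are taken at fixed velocity. This takes care of mass renormalization. The
next statement is in the spirit of \cite{CFP2}; the version we need is
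proved in Section \ref{sec:shell}.

\begin{proposition}\label{prop:shell}
For real $e$, $\sigma>0$ and $|v|\le\nu$ there is a momentum $P_v$ such
that $E_v=\inf\spec H(P_v)$ is a simple eigenvalue, with a real
normalized eigenvector $\Psi_v$. The functions $P_v=v+O(\alpha)$ and
$E_v=v^2/2+O(\alpha)$ are holomorphic in $(\alpha,v)$ on a domain
independent of $\sigma$, and they are continuous in $\sigma\in[0,1]$. The
map $v\mapsto P_v$ is a diffeomorphism onto its image, and
$\nabla_PE=v$. For $\sigma>0$ and every $m$, the vector
$(1+H_f)^m\Psi_v$ is smooth in $v$.
\end{proposition}

\subsection{Definition of the amplitudes}
Let $e$ be real and $\sigma>0$. For $\psi\in C_0^\infty$ supported in
$\{P_v:|v|<\nu\}$, let $\psi_t(P_v)=e^{-itE_v}\psi(P_v)\Psi_v$. Photon
wave functions are taken of the form
$\varphi=\vec\varepsilon\cdot\vec\varphi$ with
$\vec\varphi\in C_0^\infty(\RR^3\setminus0;\CC^3)$, and
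$\varphi_t=e^{-it|k|}\varphi$. The scattering states are
\begin{equation}\label{eq:states}
\Psi^{out/in}(\psi;\varphi_1,\dots,\varphi_n)
=\lim_{t\to\pm\infty}e^{itH}a^*(\varphi_{1,t})\cdots
a^*(\varphi_{n,t})\,\psi_t .
\end{equation}
With $\cJ=(1,\pi(P_v))$ and $z=E_{v'}+Q^0+i\eta$, define
\begin{equation}\label{eq:F}
F_n(q_1,\dots,q_n)=\lim_{\eta\downarrow0}\,(-i\eta)\Big(\Psi_{v'},\,
a(q_1)\cdots a(q_n)\big(H(P_{v'}+\vec Q)-z\big)^{-1}\cJ\Psi_v\Big).
\end{equation}
This four-vector $F_n=(F_n^0,\vec F_n)$ is the matrix element of the
current between the electron $v$ and the outgoing state
$(v',q_1,\dots,q_n)$. Thus $F_0$ is the electromagnetic form factor of
the electron, and $F^0_n$ is the vertex for bremsstrahlung in a weak
external potential, the problem of \cite{BN}. The existence of the limit
is part of Theorem \ref{thm:fact}. The connection with Compton scattering
is a reduction formula of Low's type \cite{Low}.

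\begin{lemma}\label{lem:red}
The limits \eqref{eq:states} exist in norm. If \eqref{eq:range} holds on
the supports of the wave functions, then
$\langle\Psi^{out}(\psi';\varphi_1,\dots,\varphi_n),
\Psi^{in}(\psi;\varphi)\rangle$ is the sum of the term without
scattering, $\langle\Psi^{out}(\psi';\varphi_1,\dots,\varphi_n),
\Psi^{out}(\psi;\varphi)\rangle$, and the integral of
$\overline{\psi'\varphi_1\cdots\varphi_n}\,\psi\varphi$ against
\begin{equation}\label{eq:T}
-2\pi i\,\delta(E_{v'}+Q^0-E_v-|k|)\,\delta^3(P_{v'}+\vec Q-P_v-k)\,T_n,
\qquad T_n=e\,g(k)\cdot\vec F_n .
\end{equation}
\end{lemma}

\subsection{Statement of the main results}

\begin{theorem}[Factorization]\label{thm:fact}
Under Main Assumption \ref{hyp} there are symmetric functions
$\beta_n(q_1,\dots,q_n)$, $n\ge0$, defined for all complex $|e|\le e_0$
and all $\sigma\in[0,1]$, with the following properties.
\begin{itemize}
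\item[i)] For real $e$ and $\sigma>0$ the limit \eqref{eq:F} exists,
locally uniformly in $v,v'$ and $q_j\ne0$, and
\begin{equation}\label{eq:YFS}
F_n(q_1,\dots,q_n)=e^{-\|h\|^2/2}\sum_{S\subset[n]}\beta_{|S|}(q_S)
\prod_{j\notin S}h(q_j).
\end{equation}
\item[ii)] $\beta_n$ is holomorphic in $e$, has parity $(-1)^n$ in $e$,
and is continuous in $\sigma\in[0,1]$. With $C$ depending only on
$\Lambda$ and $\nu$,
\begin{equation}\label{eq:beta}
|\beta_n(q_1,\dots,q_n)|\le C\sqrt{n!}\;\prod_{j=1}^n
C|e|\,|q_j|^{-7/5}.
\end{equation}
\item[iii)] $\beta_n$ is linear in each polarization vector. It extends
holomorphically in $q_1$ to $|\mathrm{Im}\,q_1|\le c\,|\mathrm{Re}\,q_1|$,
for some $c>0$, with the same bound.
\end{itemize}
\end{theorem}

The point of \eqref{eq:beta} is that $|q|^{-7/5}$ is square integrable at
the origin, whereas $h$ is not when $\sigma=0$. Formula \eqref{eq:YFS}
contains the soft photon theorem for any number of photons, and the
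factor $e^{-\|h\|^2/2}\sim\sigma^{\cA/2}$ accounts for all virtual
divergences. It also shows that the amplitudes become finite when they
are referred to the coherent states of \cite{Ch,Ki,KF}.

\begin{corollary}\label{cor:FK}
On the region \eqref{eq:range}, the functions $F_n/\sqrt{n!}$ are the
components of $W(h)\hat\beta$. Here $\hat\beta\in\cF\otimes\CC^4$ is
holomorphic in $e$ and converges in norm as $\sigma\to0$.
\end{corollary}

We turn to cross sections. An electron with velocity $v$ is exposed to a
beam with direction $\hat k$, fixed polarization and a flat frequency
spectrum. One observes the final velocity $v'\ne v$ and one hard photon
$q_0$. Further photons $q_1,\dots,q_m$ of total energy $Q^0\le\epsilon$
go undetected. Put
$(\Delta^0,\vec\Delta)=(E_{v'}-E_v,\,P_{v'}-P_v)+Q$. The conservation
laws give
\begin{equation}\label{eq:kin}
|k|=\frac{\vec\Delta^2-(\Delta^0)^2}{2(\hat k\cdot\vec\Delta-\Delta^0)},
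\qquad q_0=k-\vec\Delta .
\end{equation}
We fix $(v,v',\hat k)$ such that, for $e=0$ and $Q=0$, this is a
non-forward collision, with $|k|>0$, $|q_0|=|k|-\Delta^0>0$,
$\hat q_0\ne\hat k$ and $\max(|v|,|v'|)+|q_0|<\nu$. By \eqref{eq:T}, the
cross section per unit volume of final electron momentum, integrated over
the beam frequency, is
\begin{equation}\label{eq:Sigma}
\Sigma_\sigma(\epsilon)=\sum_{m=0}^\infty\frac1{m!}
\int_{Q^0\le\epsilon}dq_1\cdots dq_m\;
\frac{(2\pi)^4\sum_{\vec\varepsilon(q_0)}
|T_{m+1}(q_0,q_1,\dots,q_m)|^2}{(1-\hat k\cdot v)(1-\hat k\cdot\hat q_0)} .
\end{equation}
The two factors in the denominator are the flux factor and the Jacobian
of the energy delta function. The \emph{hard cross section}
$\Sigma_{hard}$ is the term $m=0$ without the factor $e^{-\|h\|^2}$,
evaluated at $\sigma=0$.

\begin{theorem}[Cancellation, convergence, exponentiation]\label{thm:incl}
For every such collision there are $\alpha_0,\epsilon_0>0$ such that the
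following holds for $0<\epsilon\le\epsilon_0$.
\begin{itemize}
\item[i)] For $\alpha>0$, the $m$-th term of \eqref{eq:Sigma} is
$O(\sigma^{\cA}|\log\sigma|^m)$ as $\sigma\to0$, and so tends to zero.
\item[ii)] For each $\sigma\in(0,1]$, the sum $\Sigma_\sigma(\epsilon)$
extends holomorphically to the disc $|\alpha|<\alpha_0$, where it is
bounded uniformly in $\sigma$. As $\sigma\to0$ it converges locally
uniformly on this disc to a function $\Sigma_0(\epsilon)$. In particular,
every order of perturbation theory has a limit, and the series of these
limits converges to $\Sigma_0(\epsilon)$.
\item[iii)] $\Sigma_{hard}$ is holomorphic on the same disc, and for
$0<\alpha<\alpha_0$,
\begin{equation}\label{eq:law}
\Sigma_0(\epsilon)=\frac{e^{-\gamma_E\cA/2}}{\Gamma_E(1+\cA)}
\Big(\frac\epsilon\Lambda\Big)^{\cA}
\Big(\Sigma_{hard}+O(\alpha^2\epsilon^{1/10})\Big),
\end{equation}
where $\gamma_E$ is Euler's constant and $\Gamma_E$ is the Gamma
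function.
\end{itemize}
\end{theorem}

\noindent\textbf{Remark.} To lowest order,
\[
\vec\beta_1+h\vec\beta_0=e\Big[g(q)-(v-q)\frac{v\cdot g(q)}
{\omega_v(q)+q^2/2}+v\,\frac{v'\cdot g(q)}{\omega_{v'}(q)-q^2/2}\Big]
+O(e^3).
\]
For $v=0$ this gives Thomson's amplitude $\alpha\,g(k)\cdot g(q_0)$. So
in that case $\Sigma_{hard}$ is positive and of order $\alpha^2$, unless
$q_0$ is parallel to the incoming polarization.

\subsection{Strategy of the proof}
There are three ingredients.

First, we treat the $n$ outgoing photons as additional modes of the
field, which can be created but not absorbed. The amplitudes for emission
before the hard vertex are then the components of one eigenvector of an
enlarged Hamiltonian. The same is true of emission after the vertex, if
the additional modes are given negative energy. A coherent displacement
of all modes extracts $h$ and $e^{-\|h\|^2/2}$.

Second, we perform a complex dilation \cite{BFS} of the virtual photons
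only. This places their energies and the negative energies in a common
half plane. We also conjugate by a weight that vanishes at $k=0$. The
bound \eqref{eq:beta} and the analyticity in $e$ then follow from a
single statement, namely that certain non-selfadjoint Hamiltonians have
eigenvectors close to the vacuum.

Third, we prove that statement by adding the interaction shell by shell.
This scheme is due to Pizzo \cite{Pi1} and was extended to
non-selfadjoint infrared regular problems in \cite{BBP}. In our case the
interaction is marginal. As in \cite{Pi1,CFP2}, the decisive fact is that
the velocity fluctuation has mean zero. Since positivity is not
available, we exploit this fact through a Cauchy estimate in the total
momentum.

\section{Eigenvectors of non-selfadjoint fiber Hamiltonians}
\label{sec:multi}

\subsection{Setting}
We add to the photon modes $n\ge0$ \emph{extra modes} $j=1,\dots,n$, each
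of which can be occupied at most once. The state space is
$\cF\otimes(\CC^2)^{\otimes n}$, with vectors $X=(X_I)_{I\subset[n]}$,
$X_I\in\cF$. The raising operator of mode $j$ is $a_j^*$, and
$n_j=a_j^*a_j$. Operators of different modes commute. In this section
$\dG$, $a^*$, $a$ and $L^2$-norms include a sum over the extra modes.

The \emph{data} are the following functions on the set of modes: a scale
$w>0$, with $w(k)=|k|$ for photons; a complex energy $\omega$; and
$\CC^3$-valued functions $\kappa,G_+,G_-$, with $G_-=0$ on the extra
modes. We define
\begin{gather*}
B(p)=p-\dG(\kappa)+a^*(G_+)+a(G_-),\qquad
K(p)=\tfrac12B(p)^2+\dG(\omega),\\
Z=1+\dG(w)+|\dG(\kappa)|^2 .
\end{gather*}
The operator $K(p)$ is triangular in $I$. Its diagonal blocks are
$K_I(p)=K_\emptyset(p-\kappa_I)+\omega_I$, where
$\kappa_I=\sum_{j\in I}\kappa_j$, and similarly for $\omega_I$ and $w_I$.
By $K^{>s}(p)$ we denote the operator formed from the modes with $w>s$
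alone, on their own state space.

Let $|\tau|=1$ and $\Rt z=\mathrm{Re}(\tau z)$. We assume that, for some
$C_0\ge1$ and $\gamma>0$,
\begin{itemize}
\item[(H1)] $|\omega|,|\kappa|\le C_0w$ and $\Rt\omega\ge w/C_0$;
\item[(H2)] $\Rt\big(\dG(\omega)+\frac12\dG(\kappa)^2\big)\ge(Z-1)/C_0$;
\item[(H3)] $\|\one_{w\le s}\,w^{-1/2}G_\pm\|\le\gamma s^{2/5}$ for
$s\le1$, and $\|(1+w)^2w^{-1/2}G_\pm\|\le\gamma$.
\end{itemize}
The usual relations
\[
\|a^\#(G)X\|\le\|w^{-1/2}G\|\,\|\dG(w)^{1/2}X\|+\|G\|\,\|X\|,\qquad
[\dG(\varphi),a^\#(G)]=\pm a^\#(\varphi G)
\]
remain valid with the extra modes. Hence, for $|p|\le1$, the interaction
is bounded by $C\gamma Z$. For small $\gamma$ the operator $K(p)$ is
closed on $D(Z)$, and
\begin{equation}\label{eq:graph}
\|ZX\|\le C\big(\|K(p)X\|+\|X\|\big).
\end{equation}

\begin{theorem}\label{thm:multi}
There are $\gamma_0,r,C>0$, depending only on $C_0$, such that for
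$\gamma\le\gamma_0$ one can assign to the data $p_*\in\CC^3$,
$\lambda_*\in\CC$ and $\Phi\in D(Z)$ with
\[
K(p_*)\Phi=\lambda_*\Phi,\qquad
|p_*|+|\lambda_*|+\|Z(\Phi-\Omega)\|\le C\gamma ,
\]
and with the following properties.
\begin{itemize}
\item[(a)] $p_*$, $\lambda_*$ and $\Phi_\emptyset$ depend neither on
$\tau$ nor on the extra modes. Suppose the data depend on parameters,
with $w$, $C_0$ and $D(Z)$ fixed, so that all $K^{>s}(p)$ are holomorphic
(or continuous) as bounded operators on $D(Z)$. Then so are $p_*$,
$\lambda_*$ and $\Phi\in D(Z)$.
\item[(b)] If $I\neq\emptyset$ and $\Rt\zeta\ge|\zeta|/C_0^2$, then
$K_I(p_*)-\lambda_*+\zeta$ has a bounded inverse. In particular, the
components $\Phi_I$ are determined recursively by $\Phi_\emptyset$.
\item[(c)] Let $n=0$ and $0<u(k)\le1$. If $(G_+/u,\,uG_-)$ also satisfy
{\rm(H3)}, then they lead to the same $p_*,\lambda_*$, and to an
eigenvector $\tilde\Phi$ with $\Gamma(u)\tilde\Phi=\Phi$.
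\item[(d)] Let $n=0$, $\tau=1$, and let the data be real, with
$G_+=G_-$. Then $p_*$ is the unique minimizer of $\inf\spec K(p)$ among
real $|p|\le r$. The minimum is $\lambda_*$, it is a simple eigenvalue,
and $\Phi$ is the orthogonal projection of $\Omega$ onto its eigenspace.
\end{itemize}
\end{theorem}

\subsection{The induction}
We use the scales
\[
s_{m+1}=s_m^{1+\delta},\qquad r_m=s_m^{11/20},\qquad
\rho=\frac1{8C_0^2},\qquad M_m=M_0(16\rho^{-3})^m .
\]
Here $\delta>0$ is a small absolute constant. Next $s_0$ is chosen small,
depending on $C_0$, and finally $\gamma_0$ is chosen small. The notation
$x\prec y$ means $x\le Cs_m^{-c\delta}y$, with $c$ an absolute constant
and $C=C(C_0,s_0)$. Thus $M_m\prec1$ and $s_m\prec s_{m+1}$. The choice
of $s_0$ ensures that $r_m^2\ll s_{m+1}$, $s_m\ll r_m$,
$r_{m+1}\ll r_m$ and $s_{m+1}\ll s_m$, where $\ll$ beats any constant
depending on $C_0$. We write $K^{(m)}=K^{>s_m}$ and $K^{(\infty)}=K$.

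When $m<N\le\infty$ are given, the modes with $s_N<w\le s_m$ are called
\emph{soft}, where $s_\infty=0$. For a configuration of soft modes, let
$\bar w,\bar\omega,\bar\kappa$ be the values of
$\dG(w),\dG(\omega),\dG(\kappa)$. By (H1),
\begin{equation}\label{eq:cone}
\Rt\bar\omega\ge8\rho|\bar\omega|,\qquad
\bar w\le C_0|\bar\omega|,\qquad|\bar\kappa|\le C_0^2|\bar\omega| .
\end{equation}
We call $\zeta\in\CC$ \emph{admissible} if $|\zeta|\le\rho^2s_m$ and
$|\zeta+\bar\omega|\ge\rho^4s_{m+1}$ for every soft configuration,
including the empty one. Any $\zeta$ with $|\zeta|\le\rho^2s_m$ and
$\Rt\zeta\ge\rho^4s_{m+1}$ is admissible for all $N$. We prove two
statements by induction.

\medskip
\noindent$(\cG_m)$ \emph{There is $p_m\in\CC^3$ such that $K^{(m)}(p)$
has an algebraically simple eigenvalue $\lambda_m(p)$, holomorphic on
$|p-p_m|\le3r_m$, with $\nabla\lambda_m(p_m)=0$ and
$\|\nabla^2\lambda_m(p)-1\|\le\frac12$. Setting
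$\lambda_m=\lambda_m(p_m)$, we have}
\[
\|(K^{(m)}(p)-z)^{-1}\|\le M_m|z-\lambda_m(p)|^{-1}
\quad\text{for }|z-\lambda_m|\le\rho s_m .
\]
\emph{Moreover $|p_{l+1}-p_l|\le s_l^{3/5}$ and
$|\lambda_{l+1}-\lambda_l|\le s_l^{6/5}$ for $l<m$.}

\medskip
\noindent$(\cR_m)$ \emph{For $N>m$, $|p-p_m|\le r_m$ and admissible
$\zeta$, the resolvent $R=(K^{(N)}(p)-\lambda_m+\zeta)^{-1}$ exists, and
$\|R\|\le4\rho^{-4}M_m/s_{m+1}$.}

\medskip
Far from the threshold a direct estimate suffices. Let $|p|\le4r_0$ and
$|\lambda|\le3s_0^{6/5}$. Freeze the configuration of a set of modes
whose coupling has been switched off, and let $\bar w$ be its value of
$\dG(w)$. If
\begin{equation}\label{eq:direct}
\bar w/(2C_0)+\Rt\zeta\ge\rho^4s_0,
\end{equation}
then (H1) and (H2) give
$\Rt\big(\frac12(p-\dG(\kappa))^2+\dG(\omega)-\lambda+\zeta\big)\ge cs_0Z$.
A Neumann series in the interaction then shows that the resolvent at
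$\lambda-\zeta$, multiplied by $Z$, has norm at most $C(C_0)/s_0$.

For $\gamma=0$, the vacuum is an eigenvector of $K^{(0)}(p)$ with
eigenvalue $p^2/2$. For $|p|\le4r_0$ the rest of the spectrum lies in
$\Rt z\ge4\rho s_0$. Regular perturbation theory therefore gives
$(\cG_0)$ for small $\gamma$, with an absolute constant $M_0$ and with
$p_0$, $\lambda_0$ and $\nabla^2\lambda_0-1$ of order $\gamma$. From now
on we assume $(\cG_l)$ for $l\le m$ and $(\cR_l)$ for $l<m$.

\subsection{The resolvent without the soft interaction}
Let $K^0(p)$ and $B^0=\nabla_pK^0$ be obtained from $K^{(N)}$ and $B$ by
switching off the coupling of the soft modes. On a soft configuration,
$K^0(p)$ acts as $K^{(m)}(p-\bar\kappa)+\bar\omega$. For admissible
$\zeta$ and $|p-p_m|\le2r_m$ we put
\[
R^0=(K^0(p)-\lambda_m+\zeta)^{-1},\qquad L=s_m+\bar w .
\]
The operator $L$ commutes with $K^0$, $B^0$ and $Z$, and $L\le Z$. We
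estimate $R^0$ on each configuration, according to the size of
$\zeta'=\zeta+\bar\omega$.

\smallskip
\emph{Case 1: $|\zeta'|\le\rho s_m$.} By \eqref{eq:cone}, $\bar w$ and
$|\bar\kappa|$ are $O(s_m)$. So $(\cG_m)$ applies at $p-\bar\kappa$, and
$|\lambda_m(p-\bar\kappa)-\lambda_m|\le9r_m^2\le\rho^4s_{m+1}/2$. Hence
$\|R^0\|\le2\rho^{-4}M_m/s_{m+1}$.

\smallskip
\emph{Case 2: $\rho s_m<|\zeta'|\le\rho^2s_0/2$.} Now
$|\zeta|\le\rho|\zeta'|$, so $\Rt\zeta'\ge6\rho|\zeta'|$ by
\eqref{eq:cone}. Choose $l<m$ with
$\rho^2s_{l+1}/2<|\zeta'|\le\rho^2s_l/2$. Since
$|\lambda_m-\lambda_l|\le2s_l^{6/5}$, the number
$\zeta'+\lambda_l-\lambda_m$ is admissible at step $l$. Also $\bar w$ and
$|\bar\kappa|$ are $O(s_l)$, so that $|p-\bar\kappa-p_l|\le r_l$. By
$(\cR_l)$, $\|R^0\|\le4\rho^{-4}M_l/s_{l+1}$.

\smallskip
\emph{Case 3: $|\zeta'|>\max(\rho s_m,\rho^2s_0/2)$.} Here
$|\zeta|\le2\rho|\bar\omega|\le\bar w/(4C_0)$, and \eqref{eq:direct}
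holds. Hence $\|ZR^0\|\le C(C_0)/s_0$.

\smallskip
In Cases 1 and 2 these bounds and \eqref{eq:graph} give
$\|LZR^0\|\prec1$. In all cases we obtain
\begin{equation}\label{eq:R0}
\|R^0\|\le\frac{2\rho^{-4}M_m}{s_{m+1}},\quad\|LR^0\|\prec1,\quad
\|ZR^0\|\prec s_m^{-1},\quad\|(LZ)^{1/2}R^0\|\prec s_m^{-1/2}.
\end{equation}
The key estimate is
\begin{equation}\label{eq:key}
\|LZ^{1/2}R^0B^0R^0\|\prec r_m^{-1}\qquad\text{for }|p-p_m|\le r_m .
\end{equation}
Indeed, $R^0B^0R^0=-\nabla_pR^0$. In Cases 1 and 2, \eqref{eq:key} is
therefore Cauchy's estimate for the function $LZR^0$, which is
holomorphic on $|p-p_m|\le2r_m$. In Case 3 the left side is at most
$C\|ZR^0\|^2$. Note that \eqref{eq:key} improves on the obvious bound
$s_m^{-1}$ by a power of $s_m$.

\subsection{Adding the soft interaction}
Let $A$ be the soft part of $a^*(G_+)+a(G_-)$, and put
$g_m=\gamma s_m^{2/5}$. By (H3),
\begin{equation}\label{eq:Abounds}
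\|AL^{-1/2}\|+\|L^{-1/2}A\|\le Cg_m,\qquad\|A^2L^{-1}\|\le Cg_m^2 .
\end{equation}
Commuting $A$ with $\dG(\kappa)$ or $\dG(\omega)$ gives an operator of
the same kind, with an additional factor $O(s_m)$. We have
\[
V:=K^{(N)}-K^0=B^0\cdot A+V_1,\qquad
V_1=\tfrac12A^2+\tfrac12\sum_i[\dG(\kappa_i),A_i].
\]
From \eqref{eq:R0} and \eqref{eq:Abounds},
\begin{equation}\label{eq:V}
\|V(LZ)^{-1/2}\|\le Cg_m,\qquad\|VR^0\|\prec\gamma s_m^{-1/10},\qquad
\|V_1R^0\|\prec\gamma s_m^{4/5}.
\end{equation}
Thus $VR^0$ need not be small. We shall see that its square is.

Put $Y=A+[K^0,A]R^0$, so that $AR^0=R^0Y$. The commutator $[K^0,A]$ is a
sum of terms $A'$ and $A'B^0$, where $A'$ satisfies the first bound in
\eqref{eq:Abounds} with $s_mg_m$ in place of $g_m$. Hence
$\|L^{-1/2}Y\|\prec g_m$. Now
\[
R^0VR^0=(R^0B^0R^0)\cdot Y+R^0V_1R^0 ,
\]
and \eqref{eq:R0}, \eqref{eq:key} and \eqref{eq:V} give, for
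$|p-p_m|\le r_m$,
\[
\|(LZ)^{1/2}R^0VR^0\|\prec r_m^{-1}g_m+\gamma s_m^{3/10}
\prec\gamma s_m^{-3/20}.
\]
Consequently $\|(VR^0)^2\|\prec\gamma^2s_m^{1/4}$, which is less than
$1/2$. Also $\|R^0VR^0\|\prec\gamma s_m^{-13/20}$, because $LZ\ge s_m$.
It follows that $R$ exists, that
\[
R-R^0=-R^0VR^0\,(1-VR^0)\big(1-(VR^0)^2\big)^{-1},
\]
and that
\begin{equation}\label{eq:diff}
\|R-R^0\|\prec\gamma s_m^{-3/4}.
\end{equation}
Together with \eqref{eq:R0} this proves $(\cR_m)$.

\subsection{The next eigenvalue}
Take $N=m+1$ and $|p-p_m|\le r_m$, and consider the circle
$|\zeta|=2\rho s_{m+1}$. Every non-empty soft configuration has
$|\bar\omega|\ge8\rho s_{m+1}$. So the circle is admissible, and on the
non-empty configurations $R^0$ is holomorphic inside it. The Riesz
projection of $K^0(p)$ for this circle is therefore the eigenprojection
$\Pi_m(p)$ of $K^{(m)}(p)$, tensored with the projection onto the soft
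vacuum. We use the same symbol for it.

By \eqref{eq:diff}, the Riesz projection $\Pi_{m+1}(p)$ of $K^{(m+1)}(p)$
satisfies $\|\Pi_{m+1}(p)-\Pi_m(p)\|\prec\gamma s_m^{1/4}$. So it has
rank one, and it defines a holomorphic eigenvalue $\lambda_{m+1}(p)$.
With $z=\lambda_m-\zeta$, integrate $(z-\lambda_m(p))(R-R^0)$ over the
circle. This gives
\[
|\lambda_{m+1}(p)-\lambda_m(p)|\prec\gamma s_m^{5/4}.
\]
By Cauchy's estimates, on $|p-p_m|\le r_m/2$,
\[
|\nabla\lambda_{m+1}-\nabla\lambda_m|\prec\gamma s_m^{7/10},\qquad
\|\nabla^2\lambda_{m+1}-\nabla^2\lambda_m\|\prec\gamma s_m^{3/20}.
\]
The last errors are summable in $m$, so the Hessian stays within
$O(\gamma)$ of $1$. Hence $p\mapsto p-\nabla\lambda_{m+1}(p)$ is a
contraction of this ball. Its fixed point $p_{m+1}$ satisfies
\[
|p_{m+1}-p_m|\prec\gamma s_m^{7/10},\qquad
|\lambda_{m+1}-\lambda_m|\prec\gamma s_m^{5/4}.
\]
Finally, $(z-\lambda_{m+1}(p))R$ is holomorphic inside the circle, and on
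the circle it is bounded by $16\rho^{-3}M_m=M_{m+1}$. The maximum
principle completes the proof of $(\cG_{m+1})$.

\subsection{Conclusion of the proof of Theorem \ref{thm:multi}}
Put $p_*=\lim p_m$, $\lambda_*=\lim\lambda_m$ and
$\Phi^{(m)}=\Pi_m(p_m)\Omega$. Since $\|\Pi_m(p)\|\le M_m$, Cauchy's
estimate gives
\[
\|\Pi_{m+1}(p_{m+1})-\Pi_m(p_m)\|\prec\gamma s_m^{3/20}.
\]
So $\Phi^{(m)}$ converges to a vector $\Phi$. By \eqref{eq:V} with
$N=\infty$, we have
$\|(K(p_*)-\lambda_*)\Phi^{(m)}\|\prec\gamma s_m^{2/5}$. By
\eqref{eq:graph} the convergence takes place in $D(Z)$, and $\Phi$ is an
eigenvector with the stated bounds. All rates are uniform in the data.

(a) and (c). The construction uses only Riesz projections and critical
points, so it does not involve $\tau$. Each step preserves holomorphy and
continuity. The map $X\mapsto X_\emptyset$ intertwines the operators
$K^{(m)}(p)$ with and without extra modes. The map $\Gamma(u)$
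intertwines the operators with and without the weight. Both maps fix
$\Omega$. They therefore intertwine the Riesz projections, and by
induction the functions $\lambda_m(p)$ and the points $p_m$ coincide.

(b) The number $\zeta'=\zeta+\omega_I$ satisfies
$\Rt\zeta'\ge8\rho|\zeta'|$ and $0<w_I\le C_0|\zeta'|$. If
$|\zeta'|\le\rho^2s_0/2$, argue as in Case 2, using $(\cR_l)$ for
$K_\emptyset$ with $N=\infty$. Otherwise \eqref{eq:direct} holds with
$\bar w=w_I$.

(d) The points $p_m$ are now real. Let $\lambda(p)=\inf\spec K(p)$, take
$N=\infty$, and let $p$ be real with $|p-p_m|\le r_m$. By $(\cR_l)$,
$l\le m$, and the direct estimate, neither $K(p)$ nor $K^0(p)$ has
spectrum below $\lambda_m-\rho^4s_{m+1}$. By Case 1, the bottom of the
spectrum of $K^0(p)$ is $\lambda_m(p)$. For $\zeta=s_{m+1}$ we thus have
$\|R\|^{-1}=\lambda(p)-\lambda_m+\zeta$ and
$\|R^0\|^{-1}=\lambda_m(p)-\lambda_m+\zeta$, and \eqref{eq:diff} yields
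\[
|\lambda(p)-\lambda_m(p)|\prec\gamma s_m^{5/4}.
\]
It follows that $\lambda(p_*)=\lambda_*$. Moreover
$\lambda_m(p)\ge\lambda_m+|p-p_m|^2/4$ and $r_{m+1}^2\gg s_m^{6/5}$.
Hence $\lambda(p)>\lambda_*$ whenever
$r_{m+1}/2\le|p-p_*|\le r_m/2$. This gives uniqueness, with $r=r_0/4$.

For $p=p_*$ and $\zeta=s_{m+1}$, the operator $\zeta R$ converges
strongly, as $m\to\infty$, to the spectral projection of $K(p_*)$ at
$\lambda_*$. On vectors without soft photons, $\zeta R$ differs from
$\Pi_m(p_m)$ by $o(1)$, by \eqref{eq:diff} and $(\cG_m)$. So this
spectral projection is $\lim\Pi_m(p_m)$, which has rank one. \qed

\section{Proof of factorization}\label{sec:fact}

\subsection{Outgoing photons as extra modes}
Given $q_1,\dots,q_n$, we define on $\cF\otimes(\CC^2)^{\otimes n}$
\begin{align*}
\pi^\pm(P)&=\pi(P)+\sum_j\big(\mp q_jn_j+e\,g(q_j)a_j^*\big),\\
H^\pm(P)&=\tfrac12\pi^\pm(P)^2+H_f\pm\sum_j|q_j|n_j .
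\end{align*}
For real $e$ and $\sigma>0$ let
$\cW_v^\pm=W(f_v)\exp\big(\pm\sum_jf_v(q_j)a_j^*\big)$. Conjugation with
$\cW^\pm_v$ replaces $a^\#(k)$ by $a^\#(k)+f_v(k)$, and $n_j$ by
$n_j\pm f_v(q_j)a_j^*$. Write
$\frac12(\pi^\pm)^2=\frac12(\pi^\pm-v)^2+v\cdot\pi^\pm-v^2/2$. Since
$\omega_vf_v=-e\,v\cdot g$, the conjugation removes the linear
interaction contained in $v\cdot\pi^\pm$. The result is
\begin{equation}\label{eq:conj}
\begin{aligned}
(\cW_v^\pm)^{-1}\pi^\pm(P)\,\cW_v^\pm&=v+B^\pm(p),\\
(\cW_v^\pm)^{-1}H^\pm(P)\,\cW_v^\pm&=K^\pm(p)+v\cdot P-\frac{v^2}2
-\int\omega_vf_v^2 ,
\end{aligned}
\end{equation}
where
\begin{equation}\label{eq:pP}
p=P-v-\int kf_v^2+2e\int gf_v .
\end{equation}
Here $B^\pm$ and $K^\pm$ are the operators of Section \ref{sec:multi} for
the following data, in which $G_v=eg-kf_v$:
\begin{align*}
&\text{photons:}&&\omega=\omega_v,&&\kappa=k,&&G_+=G_-=G_v;\\
&\text{extra modes:}&&\omega_j=\pm\omega_v(q_j),&&\kappa_j=\pm q_j,
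&&G_{+,j}=G_v(q_j),\quad w_j=|q_j| .
\end{align*}
These data, and the integrals in \eqref{eq:conj} and \eqref{eq:pP}, make
sense for complex $e$ and for $\sigma=0$.

\subsection{Dilation and weights}
Let $\varphi_\theta(k)=e^{-3\theta/2}\varphi(e^{-\theta}k)$. For real
$\theta$, this map has a unitary second quantization $U_\theta$, which
preserves $\Omega$ and the bilinear pairing. It changes the photon data
into $e^{-\theta}\omega_v$, $e^{-\theta}k$ and $G_{v,\theta}$. We keep
$w(k)=|k|$ and leave the extra modes unchanged. The dilated data are
holomorphic in $\theta$ in a small neighborhood $\Theta$ of the segment
$[0,i\pi/6]$. There, uniformly in $\sigma\in[0,1]$,
\[
|G_{v,\theta}(k)|+|k|\,|f_{v,\theta}(k)|\le C|e|\,|k|^{-1/2}e^{-c|k|^2}.
\]
Next we introduce the weights
\[
u(k)=\tfrac12|k|^{1/10}e^{-|k|},\qquad
u_j=\frac e{e_0}\sqrt n\,|q_j|^{-7/5},\qquad
\cT=\Gamma(u)\prod_ju_j^{n_j}.
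\]
A tilde indicates that $(G_+,G_-)$ has been replaced by $(G_+/u,\,uG_-)$
on all modes. Then $\cT\tilde K^\pm=K^\pm\cT$ and
$\cT\tilde B^\pm=B^\pm\cT$.

\begin{lemma}\label{lem:hyp}
Let $|v|+Q^0\le\nu$. The weighted and dilated data satisfy
{\rm(H1)--(H3)}, with $C_0$ depending only on $\nu$ and with
$\gamma\le Ce_0$, in the following cases:
\begin{itemize}
\item sign $+$, $\theta\in\Theta$, and $\tau=1$;
\item sign $-$, $\theta=i\pi/6$, and $\tau=e^{7\pi i/12}$.
\end{itemize}
This remains true if $v$ has a small imaginary part and if
$|\mathrm{Im}\,q_1|\le c\,|\mathrm{Re}\,q_1|$.
\end{lemma}

\begin{proof}
Consider a configuration in which the set $I$ of extra modes is occupied.
Let $\vec Q_I$ and $Q_I^0$ be their total momentum and energy. Then
$\dG(\omega)+\frac12\dG(\kappa)^2$ equals
\[
e^{-\theta}\big[H_f-(v\mp\vec Q_I)\cdot P_f\big]
+\tfrac12e^{-2\theta}\big[P_f^2\big]
\pm\big[Q_I^0-(v\mp\tfrac12\vec Q_I)\cdot\vec Q_I\big].
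\]
The first bracket is at least $(1-\nu)H_f$, and the third is at least
$(1-\nu)Q_I^0$. In the first case, the three prefactors have arguments
close to the interval $[-\pi/3,0]$. In the second case, after
multiplication by $\tau$, their arguments are $5\pi/12$, $\pi/4$ and
$-5\pi/12$. Since $|\dG(\kappa)|^2\le C(P_f^2+Q_I^0)$, this proves (H2),
and (H1) follows in the same way. Small imaginary parts of $v$ and $q_1$
change the expression by a small multiple of $H_f+Q_I^0$. For complex
$q_1$, the energy $|q_1|$ is to be read as $(q_1\cdot q_1)^{1/2}$.

For photons, $|G_{v,\theta}/u|\le C|e|\,|k|^{-3/5}e^{-c|k|^2}$. For the
extra modes, $|G_v(q_j)/u_j|\le Ce_0n^{-1/2}|q_j|^{9/10}$. Both bounds
imply (H3), uniformly in $n$.
\end{proof}

The unweighted photon data satisfy (H3) as well. We fix $e_0$ so that
Theorem \ref{thm:multi} applies, and obtain eigenvectors
$\tilde\Phi^\pm$. By parts (a) and (c), the vector
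$\Phi^\pm:=\cT\tilde\Phi^\pm$ satisfies
\[
K^\pm(p_*)\Phi^\pm=\lambda_*\Phi^\pm,\qquad
\Phi^\pm_\emptyset=\Phi_v(\theta),
\]
where $p_*,\lambda_*,\Phi_v(\theta)$ belong to the unweighted data with
$n=0$. The diagonal blocks do not involve the couplings of the extra
modes, so part (b) applies to them with or without the weight. It shows
that $\Phi^\pm_I$ depends only on $q_I$, and not on the choice of the
numbers $w_j$ and $u_j$. When we vary $q_j$ in a small neighborhood we
may therefore keep $w_j$ and $|q_j|^{-7/5}$ fixed. Then part (a) gives
holomorphy in $e,v,\theta,q_1$, and continuity in $\sigma\in[0,1]$ and in
the $q_j$.

For real $e$, $v$ and $\theta$, the characterization (d) is invariant
under $U_\theta$. Hence $p_*$ and $\lambda_*$ do not depend on $\theta$,
and $\Phi_v(\theta)=U_\theta\Phi_v(0)$. By (b), also
$\Phi^+(\theta)=U_\theta\Phi^+(0)$. By analyticity, $p_*$, $\lambda_*$
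and
\[
\cN_v:=(\Phi_v(\theta),\Phi_v(\theta))^{1/2}=1+O(e)
\]
are independent of $\theta\in\Theta$ for complex $e$ as well.

The purpose of the weight $u$ is the bound
\begin{equation}\label{eq:weight}
\|e^{a(\varphi)}\Gamma(u)\|\le\sum_{l\ge0}
\frac{\|2u\varphi\|^l}{\sqrt{l!}} .
\end{equation}
It follows from
$e^{a(\varphi)}\Gamma(u)=\Gamma(2u)\,e^{a(2u\varphi)}\,2^{-N_f}$, from
$2u\le1$, and from $\|a(\varphi)^l2^{-N_f}\|\le\sqrt{l!}\,\|\varphi\|^l$.
The function $uh_\theta$ is in $L^2$ even for $\sigma=0$, and it is
continuous in $\sigma\in[0,1]$ and holomorphic in $e$ and $\theta$.

\subsection{Proof of Proposition \ref{prop:shell}}\label{sec:shell}
Take $n=0$ and $\theta=0$. Define $P_v$ by \eqref{eq:pP} with $p=p_*$,
and put
\[
E_v=\lambda_*+v\cdot P_v-\frac{v^2}2-\int\omega_vf_v^2,\qquad
\Psi_v=\cN_v^{-1}W(f_v)\Phi_v .
\]
By \eqref{eq:conj} and Theorem \ref{thm:multi}(d), $\Psi_v$ is the unique
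ground state of $H(P_v)$, and $E_v$ is its energy. The functions $P_v$
and $E_v$ are holomorphic, bounded, and continuous in $\sigma$. They are
even in $e$, because $(-1)^{N_f}$ implements $e\to-e$. Thus
$P_v-v=O(\alpha)$ on a complex neighborhood of $|v|\le\nu$, and
$v\mapsto P_v$ is a diffeomorphism.

The operators $(1+N_f+H_f)^m\Gamma(u)$ are bounded, and $f_v$ is rapidly
decreasing and smooth in $v$ as an element of $L^2$ when $\sigma>0$. This
gives the smoothness of $(1+H_f)^m\Psi_v$. Since $p_*$ is a minimizer,
$(\Phi_v,B(p_*)\Phi_v)=0$. The Hellmann--Feynman formula now gives
$\nabla_PE=(\Psi_v,\pi(P_v)\Psi_v)=v$. \qed

\subsection{Proof of Theorem \ref{thm:fact}}
In parts A and B, $e$ is real and $\sigma>0$. Objects with the sign $+$
refer to the velocity $v$, and objects with the sign $-$ to $v'$.

\medskip\noindent\emph{A. The amplitude as a pairing.}
Let $\mathcal D=\bigcap_mD(H_f^m)$. The resolvents of $H(P)$ preserve
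$\mathcal D$, because all iterated commutators of $H(P)$ with $H_f$ are
$H(P)$-bounded. For $X\in\mathcal D$ and almost every
$(q_1,\dots,q_n)$, put $(\mathcal UX)_I=\prod_{j\in I}a(q_j)X$. The
commutation relations give
\[
\mathcal U\pi(P)=\pi^+(P)\,\mathcal U,\qquad
\mathcal UH(P)=H^+(P)\,\mathcal U .
\]
So $\mathcal U\Psi_v$ is an eigenvector of $H^+(P_v)$ with eigenvalue
$E_v$, and its component $I=\emptyset$ is $\Psi_v$. By \eqref{eq:conj}
and Theorem \ref{thm:multi}(b), it equals $\cN_v^{-1}\cW_v^+\Phi^+$.
Therefore
\[
\mathcal U\cJ\Psi_v=\cN_v^{-1}\cW_v^+\,\Xi,\qquad
\Xi:=\big(1,\,v+B^+(p_*)\big)\Phi^+ .
\]
For non-real $z$, the operators $H^\pm(P)-z$ are invertible, being
triangular with selfadjoint diagonal blocks. We have
\[
\mathcal U(H(P)-z)^{-1}\cJ\Psi_v=(H^+(P)-z)^{-1}\mathcal U\cJ\Psi_v .
\]
The right side is jointly continuous in $P$, $z$ and the $q_j\ne0$ with
their polarization vectors. This is the version meant in \eqref{eq:F}.

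Introduce the bilinear pairing
\[
[X',X]=\sum_{I\subset[n]}(X'_I,X_{[n]\setminus I}).
\]
With respect to it, $a_j^*$ is symmetric and the transpose of $n_j$ is
$1-n_j$. Hence the transpose of $H^+(P_{v'}+\vec Q)$ is
$H^-(P_{v'})+Q^0$. We identify $\cF$ with the component $I=\emptyset$.
Then the expression under the limit in \eqref{eq:F} is
\[
F_n(\eta)=\big[-i\eta\,(H^-(P_{v'})-E_{v'}-i\eta)^{-1}\Psi_{v'},\;
\mathcal U\cJ\Psi_v\big].
\]
By \eqref{eq:conj}, the first entry is
$\cN_{v'}^{-1}\cW^-_{v'}\Phi^-(\eta)$, where $\Phi^-(\eta)$ is the unique
solution of
\begin{equation}\label{eq:bra}
\big(K^-(p_*)-\lambda_*-i\eta\big)\Phi^-(\eta)
=-i\eta\,e^{\sum_jf_{v'}(q_j)a_j^*}\,\Phi_{v'},\qquad
\Phi^-(\eta)_\emptyset=\Phi_{v'} .
\end{equation}
The transpose of $\cW^-_{v'}$, multiplied by $\cW^+_v$, is
$W(h)\exp\big(\sum_jh(q_j)a_j^*\big)$. Consequently
\begin{equation}\label{eq:Feta}
F_n(\eta)=\frac1{\cN_v\cN_{v'}}\sum_{S\subset[n]}\;
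\prod_{j\notin S}h(q_j)\sum_{I\subset S}
\big(\Phi^-(\eta)_I,\,W(h)\,\Xi_{S\setminus I}\big).
\end{equation}

\medskip\noindent\emph{B. The limit $\eta\to0$.}
Consider the equations \eqref{eq:bra} for the components
$I\neq\emptyset$, with dilated data and with the photon weight $u$, and
with $\tilde\Phi_{v'}(\theta)$ in place of $\Phi_{v'}$. They are solved
recursively by inverting the diagonal blocks
$\tilde K^-_I(p_*)-\lambda_*-i\eta$. This is possible in two regimes.
\begin{itemize}
\item For large $\eta$ and all $\theta\in\Theta$. The free part then
takes values within a bounded distance of a sector close to
$-\pi/3\le\arg z\le0$. So the free part minus $i\eta$ has modulus at
least $cZ$, and a Neumann series applies.
\item For $\theta=i\pi/6$ and all $\eta\ge0$. This follows from Theorem
\ref{thm:multi}(b), since $\Rt(-i\eta)=\eta\cos(\pi/12)$.
\end{itemize}
Let $\Phi^-(\eta,\theta)$ be $\Gamma(u)$ applied to the solution. In the
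first regime it is holomorphic in $\theta$, and for real $\theta$ it
equals $U_\theta\Phi^-(\eta)$, by uniqueness. In the second regime it is
analytic in $\eta\geq0$, and at $\eta=0$ it is the eigenvector $\Phi^-$.

The components of $\Xi(\theta)$ also lie in the range of $\Gamma(u)$. We
claim that
\begin{equation}\label{eq:cont}
\big(\Phi^-(\eta)_I,\,W(h)\,\Xi_{S\setminus I}\big)=e^{-\|h\|^2/2}
\big(e^{a(h_\theta)}\Phi^-(\eta,\theta)_I,\;
e^{-a(h_\theta)}\Xi(\theta)_{S\setminus I}\big)
\end{equation}
in both regimes, for $\eta>0$. For large $\eta$ and real $\theta$ this is
the identity $W(h)=e^{-\|h\|^2/2}e^{a^*(h)}e^{-a(h)}$ combined with
dilation invariance. By \eqref{eq:weight} the right side is holomorphic
in $\theta$, so \eqref{eq:cont} holds for large $\eta$ and
$\theta=i\pi/6$. Both sides are then real analytic in $\eta>0$, which
proves the claim.

For $\theta=i\pi/6$, the right side of \eqref{eq:cont} is jointly
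continuous in $\eta\ge0$ and the momenta. Inserting it in \eqref{eq:Feta}
proves i), with
\begin{equation}\label{eq:betadef}
\beta_n=\frac1{\cN_v\cN_{v'}}\sum_{I\subset[n]}
\big(e^{a(h_\theta)}\Phi^-_I,\;e^{-a(h_\theta)}\Xi_{[n]\setminus I}\big)
\Big|_{\theta=i\pi/6}.
\end{equation}

\medskip\noindent\emph{C. The remainders.}
We take \eqref{eq:betadef} as the definition of $\beta_n$ for complex $e$
and all $\sigma\in[0,1]$. We have $\Phi^-=\cT\tilde\Phi^-$ and
$\Xi=\cT\,(1,v+\tilde B^+(p_*))\tilde\Phi^+$. By Theorem
\ref{thm:multi}, the vectors to the right of $\cT$ are bounded uniformly
in $n$, $q_j$, $e$ and $\sigma$. With \eqref{eq:weight} we obtain
\[
|\beta_n|\le C\,2^n\prod_j|u_j|
=C\,2^nn^{n/2}\prod_j\frac{|e|}{e_0}\,|q_j|^{-7/5}.
\]
Since $n^n\le3^nn!$, this is \eqref{eq:beta}. Holomorphy in $e$ and
$q_1$, and continuity in $\sigma$, are inherited from $\tilde\Phi^\pm$
and $uh_\theta$. Symmetry and linearity in the polarization vectors
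follow from the recursion for the components. The parity follows from
\eqref{eq:YFS}, because $F_n$ has parity $(-1)^n$ and $h$ is odd. \qed

\begin{proof}[Proof of Corollary \ref{cor:FK}]
Set $\beta_n=0$ outside \eqref{eq:range}, and let $\beta$ be the vector
with components $\beta_n/\sqrt{n!}$. Put
$u_1(q)=\frac12\min(|q|,1)^{1/20}$. By \eqref{eq:beta}, the vector
$\Gamma(u_1)^{-1}\beta$ lies in $\cF\otimes\CC^4$ for small $e_0$. It is
holomorphic in $e$ and continuous in $\sigma\in[0,1]$, and the same is
true of $u_1h\in L^2$. By \eqref{eq:weight} with $u_1$ in place of $u$,
the vector $\hat\beta=e^{a(h)}\beta$ has the stated properties. Finally
$W(h)\hat\beta=e^{-\|h\|^2/2}e^{a^*(h)}\beta$, which is \eqref{eq:YFS}.
\end{proof}

\section{Summation over soft photons}\label{sec:sum}

We now prove Theorem \ref{thm:incl}.

\subsection{Separation of the Poisson process}
By Proposition \ref{prop:shell} and the assumptions on the collision, the
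momenta $k$ and $q_0$ in \eqref{eq:kin} are holomorphic functions of
$(\alpha,Q)$ near $0\in\CC\times\CC^4$. We choose the polarization
vectors of $q_0$ holomorphically. By \eqref{eq:YFS},
\[
T_{m+1}=e^{-\|h\|^2/2}\sum_{S\subset[m]}t_{|S|}(q_S;Q)
\prod_{j\notin S}h(q_j),
\]
where
\[
t_l(q_1,\dots,q_l;Q)=e\,g(k)\cdot\big[\vec\beta_{l+1}(q_0,q_1,\dots,q_l)
+h(q_0)\vec\beta_l(q_1,\dots,q_l)\big].
\]
Here $Q$ enters through $k$ and $q_0$, and we regard it as an independent
variable. For $\alpha_0$ and $\epsilon_0$ small, Theorem \ref{thm:fact}
shows that $t_l$ is holomorphic in $(e,Q)$ for $|e|^2<\alpha_0$ and
$|Q|<4\epsilon_0$, provided $\sum|q_j|\le\epsilon_0$. It is continuous in
$\sigma\in[0,1]$, and
\[
|t_l|\le C|e|^2\sqrt{l!}\,\prod_jC|e|\,|q_j|^{-7/5}.
\]
Since $\|h\|^2=\cA\log(1/\sigma)+O(1)$, part i) follows at once.

For complex $e$ and $Q$ we replace $\overline{t_l}$ by its holomorphic
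extension $t_l^\#(e,Q)=\overline{t_l(\bar e,\bar Q)}$, and $\|h\|^2$ by
$\int h^2$. Expanding $|T_{m+1}|^2$ gives a sum over pairs of sets
$S,S'$. Each photon outside $S\cup S'$ carries the factor $h(q)^2$. We
collect these photons in the measure $\mu_\sigma$ on $\RR^4$ defined by
\[
\int\phi\,d\mu_\sigma=e^{-\int h^2}\sum_{m\ge0}\frac1{m!}
\int\phi\Big(\sum_{j=1}^m(|q_j|,q_j)\Big)\prod_{j=1}^mh(q_j)^2\,dq_j .
\]
For $\sigma>0$ all sums converge absolutely, and we obtain
\begin{equation}\label{eq:sum}
\Sigma_\sigma(\epsilon)=\sum_{l\ge0}\frac1{l!}\int dq_1\cdots dq_l
\int\mu_\sigma(dQ')\,\one_{Q^0\le\epsilon}\;d_l(q_1,\dots,q_l;Q).
\end{equation}
Here $Q=Q'+\sum_{j\le l}(|q_j|,q_j)$, and $d_l$ is the product of the
kinematic factor in \eqref{eq:Sigma} with
\[
\sum_{\vec\varepsilon(q_0)}\;\sum_{S\cup S'=[l]}t_{|S|}(q_S;Q)\,
t^\#_{|S'|}(q_{S'};Q)\prod_{j\in[l]\setminus S}h(q_j)
\prod_{j\in[l]\setminus S'}h(q_j).
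\]
The function $d_l$ is even in $e$, hence holomorphic in $(\alpha,Q)$.
Every photon in it belongs to $S$ or to $S'$. Therefore
\begin{equation}\label{eq:dl}
|d_l|\le C|\alpha|^2\,l!\prod_{j=1}^lC|\alpha|\,|q_j|^{-29/10},
\end{equation}
and the right side is integrable at $q_j=0$. At $\sigma=0$ we have
$d_0(0)=\Sigma_{hard}$, which is thus holomorphic in $\alpha$.

\subsection{Uniform bounds for complex $\alpha$}
For $\alpha>0$, $\mu_\sigma$ is a probability measure. For other values
of $\alpha$ its total variation diverges as $\sigma\to0$, and we need the
following substitute.

\begin{lemma}\label{lem:poisson}
For small $\alpha_0$, and for $|\alpha|<\alpha_0$, $0<t\le1$ and
$y\in\RR^4$, the function
$D_\sigma(t,y)=\int\one_{Q^0\le t}\,e^{iy\cdot Q}\,d\mu_\sigma(Q)$
satisfies
\[
|D_\sigma(t,y)|\le C(1+|y|)^{3/2}\,t^{-1/2},
\]
uniformly in $\sigma\in(0,1]$. It is holomorphic in $\alpha$ and
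converges as $\sigma\to0$.
\end{lemma}

\begin{proof}
For $\mathrm{Re}\,z\ge1$,
\[
\hat\mu(z):=\int e^{-zQ^0+iy\cdot Q}\,d\mu_\sigma
=\exp\Big(-\alpha\int_{S^2}\mathsf b(\hat q)\,
\ell_\sigma\big(z-iy\cdot(1,\hat q)\big)\,d\hat q\Big),
\]
where $\ell_\sigma(z)=\int_0^\infty(1-e^{-zr})\chi_\sigma(r)^2\,dr/r$.
From $|1-e^{-zr}|\le\min(2,|z|r)$ we get
$|\ell_\sigma(z)|\le2\log|z|+C$. The total variation of $\chi_\sigma^2$
is bounded uniformly in $\sigma$, so integration by parts gives
$|\ell_\sigma'(z)|\le C/|z|$. For small $\alpha_0$ it follows that
\[
\big|\partial_z\big(\hat\mu(z)/z\big)\big|\le C(1+|y|)^{3/2}|z|^{-3/2}.
\]
The Laplace transform of $D_\sigma(\cdot,y)$ is $\hat\mu(z)/z$. Hence
\[
t\,D_\sigma(t,y)=-\frac1{2\pi i}\int_{\mathrm{Re}\,z=1/t}e^{zt}\,
\partial_z\big(\hat\mu(z)/z\big)\,dz .
\]
This proves the bound. Since $\ell_\sigma\to\ell_0$ and
$\ell_\sigma'\to\ell'_0$ pointwise, convergence follows by dominated
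convergence.
\end{proof}

In \eqref{eq:sum} only real $Q$ with $|\vec Q|\le Q^0\le\epsilon_0$
occur. Multiply $d_l$ by a fixed smooth function of $Q$ that equals $1$
on this set and is supported in $|Q|<3\epsilon_0$. By Cauchy's estimates,
the Fourier transform of the product is bounded by $C(1+|y|)^{-6}$ times
the right side of \eqref{eq:dl}. We apply Lemma \ref{lem:poisson} with
$t=\epsilon-\sum|q_j|$. The $l$-th term of \eqref{eq:sum} is then bounded
by
\[
C(C|\alpha|)^{l+2}\int_{\sum r_j\le\epsilon}
\Big(\epsilon-\sum_jr_j\Big)^{-1/2}\prod_jr_j^{-9/10}\,dr_j
\le C\,(C'|\alpha|)^{l+2}\,\epsilon^{\,l/10-1/2},
\]
by Dirichlet's integral. This is summable for $|\alpha|<\alpha_0$, with
$\alpha_0$ independent of $\sigma$ and $\epsilon$. By dominated
convergence, $\Sigma_\sigma(\epsilon)$ converges for each $\alpha$ as
$\sigma\to0$. Vitali's theorem completes the proof of ii).

\subsection{The power law}
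Let $\alpha>0$. The limit of $\hat\mu$ is the transform of a probability
measure $\mu_0$, namely the law of the total four-momentum of a Poisson
process with intensity $h(q)^2dq$ at $\sigma=0$. Thus \eqref{eq:sum}
holds for $\sigma=0$. On the domain of integration,
$d_0(Q)=\Sigma_{hard}+O(\alpha^2\epsilon)$. By \eqref{eq:dl} and the
positivity of $\mu_0$, the terms with $l\ge1$ add up to at most
$C\alpha^3\epsilon^{1/10}\mu_0(Q^0\le\epsilon)$. Therefore
\begin{equation}\label{eq:almost}
\Sigma_0(\epsilon)=\mu_0(Q^0\le\epsilon)\,
\big(\Sigma_{hard}+O(\alpha^2\epsilon^{1/10})\big).
\end{equation}

It remains to do the classical computation of the first factor. The
photon energies form a Poisson process with intensity
$\cA\,e^{-r^2/\Lambda^2}dr/r$. The probability that none of them exceeds
$\epsilon$ is
\[
\exp\Big(-\cA\int_\epsilon^\infty e^{-r^2/\Lambda^2}\frac{dr}r\Big)
=\Big(\frac\epsilon\Lambda\Big)^{\cA}e^{\gamma_E\cA/2}
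\big(1+O(\epsilon^2)\big).
\]
On $(0,\epsilon)$ the intensity differs from $\cA\,dr/r$ by a measure of
mass $O(\epsilon^2)$. For the intensity $\cA\,dr/r$ on $(0,\epsilon)$,
the sum of the energies divided by $\epsilon$ has the Laplace transform
\[
\exp\Big(-\cA\int_0^1(1-e^{-zr})\frac{dr}r\Big)=e^{-\gamma_E\cA}z^{-\cA}
\exp\Big(-\cA\int_1^\infty e^{-zr}\frac{dr}r\Big).
\]
The last factor is the transform of a unit mass at $0$ plus a measure
supported in $[1,\infty)$, so it does not affect the law on $[0,1]$. The
probability of $[0,1]$ is therefore $e^{-\gamma_E\cA}/\Gamma_E(1+\cA)$.
Multiplying the two probabilities and inserting the result in
\eqref{eq:almost} gives \eqref{eq:law}. \qed

\appendix
\section{Proof of the reduction formula}

We prove Lemma \ref{lem:red}. The existence of the limits is Cook's
argument, as in \cite{FGS}. By Proposition \ref{prop:shell}, for every
$m$ the vectors $(1+H_f)^m\psi_t$ and $(1+H_f)^m\nabla_x\psi_t$ have the
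form $Y_t(P)=e^{-itE}Y(P)$, with $Y\in C_0^\infty(\RR^3;\cF)$. Since
$e^{iy\cdot x}$ translates $P$, Taylor's formula gives
\[
\|(e^{iy\cdot x/t}-e^{iy\cdot\nabla E})Y_t\|\le C(1+|y|^2)/|t| .
\]
Fix $\nu_1\in(\nu,1)$. Integrate this estimate against the Fourier
transform of a smooth function that equals $1$ on the ball of radius
$\nu$ and vanishes outside the ball of radius $\nu_1$. We obtain
\begin{equation}\label{eq:prop}
\|\one_{|x|\ge\nu_1|t|}\,Y_t\|=O(|t|^{-1}).
\end{equation}
The functions
$G_{j,t}(x)=\int\varphi_j(k)g(k)e^{ik\cdot x-it|k|}dk$ solve the wave
equation. By stationary phase they are $O(|t|^{-1})$ uniformly in $x$,
and $O(|t|^{-2})$ for $|x|\le\nu_1|t|$.

The time derivative of the vector in \eqref{eq:states} is a finite sum of
terms. In each of them, one creation operator is replaced by
$eG_{j,t}\cdot(-i\nabla_x+eA(x))$, or two are replaced by
$e^2G_{j,t}\cdot G_{l,t}$. All field operators commute with functions of
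$x$ and are bounded relative to powers of $H_f$. By \eqref{eq:prop} the
derivative is $O(t^{-2})$ in norm. So the limits exist.

For one photon, this derivative and \eqref{eq:pull} give
\[
\Psi^{in}(\psi;\varphi)=\Psi^{out}(\psi;\varphi)
-i\int_{\RR}e^{itH}\xi_t\,dt,
\]
where, with $P_v=P-k$,
\[
\xi_t(P)=\int dk\,\varphi(k)\psi(P_v)\,e^{-it(|k|+E_v)}\,
e\,g(k)\cdot\pi(P_v)\Psi_v .
\]
The vector $e^{-itH}\Psi^{out}(\psi';\varphi_1,\dots,\varphi_n)$ is the
outgoing state with freely evolved wave functions. We write it as an Abel
limit, $\lim_{\eta\downarrow0}\eta\int_0^\infty e^{-\eta s}(\cdots)\,ds$,
of the vectors in \eqref{eq:states} at time $s$. In its scalar product
with $\xi_t$, the $s$-integral is
\[
\eta\int_0^\infty e^{-is(H(P)-z)}ds=-i\eta\,(H(P)-z)^{-1},\qquad
z=E_{v'}+Q^0+i\eta,
\]
with $P=P_{v'}+\vec Q$. By Theorem \ref{thm:fact} i), the limit
$\eta\to0$ can be taken under the momentum integrals. Thus
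$\langle\Psi^{out},e^{itH}\xi_t\rangle$ is the integral of the wave
functions against
\[
e^{it(E_{v'}+Q^0-E_v-|k|)}\,\delta^3(P_{v'}+\vec Q-P_v-k)\,T_n .
\]
At fixed outgoing momenta, the derivative of $|k|+E_v$ with respect to
$|k|$ is $1-\hat k\cdot v>0$. The integral over $t$ therefore produces
$2\pi$ times the energy delta function, which proves \eqref{eq:T}. \qed

\end{document}
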